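\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Dehn}{\operatorname{Dehn}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pr}{\operatorname{pr}}
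\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\renewcommand{\theenumi}{\roman{enumi}}

\title[Linear groups with large Dehn functions]{Zeta-maps and linear groups with arbitrarily large Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer Gersten's question on the Dehn functions of linear groups. For every recursive function $f$ we construct finitely presented groups with Dehn function at least $f$ in each of three classes: subgroups of $\SL_{400}(\F[t])$, soluble linear groups of characteristic $p$, and subgroups of right-angled Artin groups. Groups in the last class are linear over $\Z$. Thus no recursive function bounds the Dehn functions of finitely presented linear groups, in any characteristic.
\end{abstract}

\maketitle

\section{Introduction}

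The Dehn function of a finitely presented group measures the cost of solving its word problem by applying defining relations. In a group of matrices one can solve the word problem quickly by multiplying out instead. We shall prove that this places no recursive bound on the Dehn function. Recall that for $G=\langle X\mid \mathcal R\rangle$,
$$\Dehn_G(n)=\max\{\Area(w)\mid w=1 \text{ in } G,\ |w|\le n\},$$
where $\Area(w)$ is the smallest number of conjugates of relators and their inverses whose product is freely equal to $w$.

Exponential Dehn functions are common among linear groups; the Baumslag--Solitar group ${\rm BS}(1,2)$ and $\SL_3(\Z)$ are examples. Among subgroups of right-angled Artin groups one finds exponential Dehn functions \cite{Br13} and polynomial ones of every degree \cite{BSo}. Gersten asked whether there is a uniform upper bound for the Dehn functions of finitely presented linear groups; see \cite{Ge} and the introduction to \cite{KMS}. The closest earlier result is that of Kharlampovich, Myasnikov and Sapir \cite{KMS}, who settled the corresponding question for residually finite groups: they built finitely presented, residually finite, soluble groups whose Dehn functions exceed any given recursive function. They left the linear case open, and we know of no finitely presented linear group in the literature whose Dehn function has been shown to be more than exponential.

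\begin{theorem}\label{t:fields}
Let $\mathbb K$ be a field that is not algebraic over a finite field. For every recursive function $f:\N\to\N$ there exist $N$ and a finitely presented group $G<\SL_N(\mathbb K)$ with $\Dehn_G\gtrsim f$.
\end{theorem}

\begin{corollary}
In each characteristic, there is no recursive function $h$ such that $\Dehn_G\lesssim h$ for all finitely presented linear groups $G$.
\end{corollary}

Neither hypothesis of Theorem~\ref{t:fields} can be relaxed. Over the excluded fields, finitely generated linear groups are finite. And a finitely presented linear group has a solvable word problem, so its Dehn function is recursive.

In positive characteristic the size of the matrices need not depend on $f$, and over a larger field the groups can be chosen to be soluble, of derived length at most $3$.

\begin{theorem}\label{t:p}
For every prime $p$ and every recursive $f$, there is a finitely presented group $G<\SL_{400}(\F[t])$ with $\Dehn_G\gtrsim f$.
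\end{theorem}

\begin{theorem}\label{t:sol}
For every prime $p$ and every recursive $f$, there is a finitely presented group $G<\GL_{7p^2+22}(\F(x_1,\dots,x_7))$ with $\Dehn_G\gtrsim f$ that has a normal subgroup, nilpotent of class at most $2$, with quotient $\Z^{14}$.
\end{theorem}

Right-angled Artin groups are linear over $\Z$ \cite{DJ}, so Theorem~\ref{t:fields} follows from Theorem~\ref{t:p} and the next result.

\begin{theorem}\label{t:raag}
For every recursive $f$, some right-angled Artin group has a finitely presented subgroup $G$ with $\Dehn_G\gtrsim f$.
\end{theorem}

\noindent Our methods do not decide whether a single group $\SL_N(\Z)$ will serve for all $f$, nor whether there are soluble examples in characteristic zero.
\bigskip

Our constructions start from an idea that Bridson and Riley \cite{BR} used for a different purpose, namely to find new conjugator length functions. (See \cite{BRS} for a survey of these functions.) Let $1\to Z\to \wt H\to H\to 1$ be a central extension and let $g\in \wt H$. Conjugating $g$ by an element that centralises it modulo $Z$ multiplies it by an element of $Z$. This defines a homomorphism $\zeta_g$ with values in $Z$, which they call a \emph{zeta-map}. The elements $g$ and $gz$ are conjugate exactly when $z$ is in the image of $\zeta_g$, and the conjugator must be long if $z$ has no short preimage. The point of \cite{BR} is that this can happen when $z$ is a short commutator in $\wt H$.

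We turn long conjugators of this kind into large area. If $g$ is conjugate to $gz$, then the relation $g=1$ implies $z=1$. So if the images of finitely many zeta-maps generate $Z$, then finitely many relations kill $Z$, even if $Z$ is not finitely generated. In our examples $Z$ is a vector space whose basis encodes the configurations of a counter machine, and the zeta-maps add up to $1-\Phi$, where $\Phi$ is the transition operator. The machine always halts, so $1-\Phi$ is invertible. This makes the quotient group, which is linear, finitely presented. But the preimage of a configuration is the sum of all the configurations in its run, and a van Kampen diagram for $z$ has to be large enough to contain conjugators that record this run. (A passage in the opposite direction, from area to conjugator length, is made by other means in \cite{GW}.)

\subsection*{Outline}
Section~\ref{s:prelim} lists the results that we quote. In Section~\ref{s:machines} we describe the operator $1-\Phi$ in terms of endomorphisms of a commutative ring $R$. In Section~\ref{s:zeta} we realise it as a sum of zeta-maps in the units of a triangular ring $\wt A$, and pass to a quotient ring $A$. Our groups will be $E_5(A)$ and a soluble group of units of $A$. We prove that they are linear in Section~\ref{s:linear} and finitely presented in Section~\ref{s:fp}. Section~\ref{s:area} contains the main estimate, from which Theorems~\ref{t:p} and~\ref{t:sol} follow in Section~\ref{s:proofs}. The estimate is homological, and this allows us to transfer it to a fibre product of small cancellation groups in Section~\ref{s:raag}.

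\begin{remark}[Sources of the other ingredients]
The shape of $\wt A$ is that of Abels' group \cite{Ab}. The idea of running a counter machine inside such a group is due to Kharlampovich \cite{Kh} and underlies \cite{KMS}. Machines that halt from every configuration go back to Davis \cite{Da} and are also used in \cite{KMS}. Our two encodings of counters adapt Conway's iterations \cite{Co} and the digit operators of Christol \cite{Ch}. Inverting $1-x$ to obtain a finite presentation is Baumslag's device \cite{Ba}. Fibre products were used in \cite{Br13} to make subgroups of right-angled Artin groups, and the link between their relations and spheres in the common quotient comes from \cite{BBMS}. Distorted area was used to make spheres of large filling volume in \cite{BBD}.
\end{remark}

\section{Preliminaries}\label{s:prelim}

For functions $\N\to\N$, the notation $f\lesssim g$ means that $f(n)\le Cg(Cn+C)+Cn+C$ for some $C>0$. Up to the resulting equivalence, Dehn functions are unaffected by changing the finite presentation or passing to a subgroup of finite index. We put $[x,y]=xyx^{-1}y^{-1}$, so that
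\begin{equation}\label{e:comm}
[xy,z]=x[y,z]x^{-1}\,[x,z],\qquad [x,yz]=[x,y]\;y[x,z]y^{-1}.
\end{equation}
The letter $C$ denotes a constant that may grow from line to line. It may depend on the machine and on the presentations, but never on the parameters $n$ and $d$.

We use van Kampen's Lemma in the following form \cite{Br02}.

\begin{lemma}\label{l:vk}
Given a finite presentation, every word $w$ that represents the identity is freely equal to a product of $\Area(w)$ terms $\gamma r^{\pm1}\gamma^{-1}$, where $r$ is a relator and $|\gamma|\le |w|+C\Area(w)$.
\end{lemma}

For a ring $A$, let $E_n(A)$ be the group generated by the elementary matrices $E_{ij}(x)$, let $\St_n(A)$ be the Steinberg group, and let $K_2(n,A)$ be the kernel of $\St_n(A)\to E_n(A)$. We shall need the following results.

\begin{itemize}
\item[(F1)] Let $T$ be a finitely generated abelian group and $W$ a finitely generated $\Z T$-module. Suppose that for each non-zero homomorphism $\chi:T\to\mathbb R$, the module $W$ is finitely generated over one of the monoids $\{\chi\ge0\}$ and $\{\chi\le 0\}$. Then $W\rtimes T$ is finitely presented \cite{BS}.
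\item[(F2)] If $A$ is a finitely presented ring and $n\ge4$, then $\St_n(A)$ is finitely presented \cite{KM}.
\item[(F3)] If $A$ has stable rank at most $2$, then $K_2(5,A)\cong K_2(A)$ \cite{vdK}. For a triangular ring, $K_2\left(\begin{smallmatrix}A_1&W\\0&A_2\end{smallmatrix}\right)\cong K_2(A_1)\oplus K_2(A_2)$ \cite{DG}. Also $K_2(\F)=K_2(\F[t])=0$ \cite{We}.
\item[(F4)] The group $\SL_N(\F[t])$ is of type $F_{N-2}$ \cite{BKW}. An HNN extension of a group of type $F_3$ over a finitely presented subgroup is of type $F_3$ \cite{Bi}.
\item[(F5)] If $1\to N\to\Gamma\to H\to 1$ is exact, with $N$ finitely generated, $\Gamma$ finitely presented and $H$ of type $F_3$, then the fibre product $\Gamma\times_H\Gamma$ is finitely presented \cite{BBMS}.
\item[(F6)] A finitely presented $C'(1/6)$ group has a subgroup of finite index that embeds in a right-angled Artin group \cite{Wi, Ag, HW}.
\end{itemize}

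\section{Counter machines and the operator $1-\Phi$}\label{s:machines}

A \emph{counter machine} has finitely many states and finitely many counters, which take values in $\N$. Each state $s$ carries one instruction, of one of three kinds:
\begin{itemize}
\item \emph{halt};
\item \emph{increment}: add $1$ to counter $i$ and go to $s'$;
\item \emph{test}: if counter $i$ is positive, subtract $1$ from it and go to $s'$; otherwise go to $s''$.
\end{itemize}
A \emph{configuration} is a state together with values for the counters.

\begin{lemma}\label{l:machine}
For every recursive $h:\N\to\N$ there is a machine with seven counters that halts from every configuration, and has a state $s_0$ such that the run from $(s_0;n,0,\dots,0)$ takes at least $h(n)$ steps.
\end{lemma}

\begin{proof}
Three counters suffice to compute any recursive function \cite{Mi}. Let $\cM_0$ be a three-counter machine computing $h(n)+n$. It halts on every input $(n,0,0)$, after at least $h(n)$ steps. Add four counters $x,b,e,z$, listing $x$ first, and run the following program, which begins at $s_0$.
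\begin{enumerate}
\item Empty $e$, $z$ and the counters of $\cM_0$. Add $1$ to $b$.
\item Copy $x$ into the input counter of $\cM_0$, and copy $b$ into $e$. (To copy a counter, empty it into both the target and $z$, then empty $z$ back into it.)
\item Run $\cM_0$ from its initial state, halting if it halts. Before each step, return to (i) if $e=0$, and subtract $1$ from $e$ if not.
\end{enumerate}
Each loop within a stage decreases a counter that it does not increase. So from any configuration the machine either halts or reaches $s_0$. From then on, successive visits to $s_0$ have the same value of $x$ and increasing values of $b$, and stage (iii) performs the first $b$ steps of $\cM_0$ on $(x,0,0)$. So the machine halts, and it does so only after a complete run of $\cM_0$ on $(x,0,0)$.
\end{proof}

For the rest of the paper we fix a prime $p$ and a recursive function $f$, which we may assume is non-decreasing. Put $F(n)=f(2^{n^2})+n^2$, and let $\cM$ be the machine that Lemma~\ref{l:machine} provides for $h=2^F$. We write $L(n)$ for the number of configurations in the run from $(s_0;n,0,\dots,0)$. Thus $L(n)\ge 2^{F(n)}$. Each of our theorems will be proved by checking the following criterion.

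\begin{lemma}\label{l:criterion}
Suppose that a finitely presented group $G$ has words $w_n$, for $n\ge1$, that represent the identity and satisfy
$$|w_n|\le C^n\quad\text{and}\quad L(n)\le C\big(|w_n|+\Area(w_n)\big)^7.$$
Then $\Dehn_G\gtrsim f$.
\end{lemma}

\begin{proof}
We may assume $C\ge2$. As $F(n)\ge n^2$, for large $n$ we have
$$\Area(w_n)\ge C^{-1/7}2^{F(n)/7}-C^n\ge F(n).$$
Given a large $m$, choose $n$ with $C^n\le m<C^{n+1}$. Then $m\le 2^{n^2}$, so $\Dehn_G(m)\ge F(n)\ge f(m)$.
\end{proof}

Next we store the counters in a basis of a commutative ring.

\begin{definition}\label{d:counter}
A \emph{counter ring} is a finitely generated commutative $\F$-algebra $R$ with an $\F$-basis $\cB$, a function $\nu=(\nu_1,\dots,\nu_7):\cB\to\N^7$ and, for $i=1,\dots,7$, an algebra endomorphism $\sigma_i$ and a finite set $D_i\subset R$ containing two distinct elements $1$ and $\delta_i$, such that:
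\begin{itemize}
\item[(R1)] $(\delta,u)\mapsto \delta\,\sigma_i(u)$ is a bijection $D_i\times\cB\to\cB$;
\item[(R2)] $\nu(\delta_i\sigma_i(u))$ is obtained from $\nu(u)$ by adding $1$ to the $i$-th coordinate, while $\nu_i(\delta\,\sigma_i(u))=0$ for $\delta\in D_i\smallsetminus\{\delta_i\}$;
\item[(R3)] there exist $t\in R$ and integers $1\le m_n\le C^n$, for $n\ge 1$, with $t^{m_n}\in\cB$ and $\nu(t^{m_n})=(n,0,\dots,0)$;
\item[(R4)] for each finite $S\subset R$ there is a constant $C$ such that, for all $d\ge1$, the products of at most $d$ elements of $S$ all lie in the span of one set of at most $Cd^7$ elements of $\cB$.
\end{itemize}
\end{definition}

By (R1), $\sigma_i$ maps $\cB$ injectively into itself, and $D_i$ is a basis for $R$ as a $\sigma_i(R)$-module.

\begin{lemma}\label{l:rings}
The rings
$$R_1=\F[t]\quad\text{and}\quad R_2=\F\big[x_i^{\pm1},(1-x_i)^{-1}\mid 1\le i\le 7\big]$$
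are counter rings, with $\sum|D_i|$ equal to $58$ and $7p^2$ respectively.
\end{lemma}

\begin{proof}
For $R_1$, let $\ell_1=2,\dots,\ell_7=17$ be the first seven primes. Take $\cB=\{t^m\mid m\ge0\}$ and let $\nu_i(t^m)$ be the $\ell_i$-adic valuation of $m+1$. Put $\sigma_i(t)=t^{\ell_i}$, $D_i=\{1,t,\dots,t^{\ell_i-1}\}$ and $\delta_i=t^{\ell_i-1}$. For $0\le r<\ell_i$, the number $r+\ell_im+1$ is prime to $\ell_i$ unless $r=\ell_i-1$, when it equals $\ell_i(m+1)$. This gives (R2). The other conditions are clear, with $m_n=2^n-1$.

For $R_2$, first consider one variable. Let $q=p^2\ge4$ and let $\sigma$ be the endomorphism $u(x)\mapsto u(x^q)=u^q$ of $\F[x^{\pm1},(1-x)^{-1}]$. Let $D$ be obtained from $\{1,x,\dots,x^{q-1}\}$ by replacing $x^2$ with
$$(1-x)^{q-1}=1+x+\dots+x^{q-1}.$$
Then $D$ is a basis of $\F(x)$ over $\F(x^q)$. Define
$$\cB_0=\{1,\ x^{-1},\ (1-x)^{-1}\},\qquad \cB_{j+1}=\{\delta u^q\mid \delta\in D,\ u\in\cB_j\}.$$
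By induction, $\cB_j$ consists of $3q^j$ linearly independent functions whose poles have order at most $q^j$ at $0$ and $1$, and at most $q^j-1$ at $\infty$. By partial fractions, the elements of our ring that satisfy these bounds form a space of dimension $3q^j$, so $\cB_j$ is a basis for it.

Each $u\in\cB_0$ satisfies $u=\delta u^q$, where $\delta$ is $1$, $x^{q-1}$ or $(1-x)^{q-1}$. Hence the sets $\cB_j$ are nested, their union is a basis for the ring, and each member of the union is uniquely $\delta u^q$ with $\delta\in D$ and $u$ in the union. Define $\nu(xu^q)=\nu(u)+1$, and $\nu(\delta u^q)=0$ for $\delta\neq x$. This recursion terminates because $\delta\ne x$ for the elements of $\cB_0$.

Now $R_2$ is the tensor product of seven copies of this ring. Give it the product basis, let $\sigma_i$, $D_i$ and $\nu_i$ be the above data in the $i$-th factor, and put $\delta_i=x_i$. Then (R1) and (R2) hold, and (R3) holds with $t=x_1$ and $m_n=1+q+\dots+q^{n-1}$. For (R4), a product of at most $d$ elements of $S$ has poles of order less than $Cd$ in each variable. So it lies in the span of $\cB_j^{\otimes 7}$, where $j$ is least with $q^j\ge Cd$.
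\end{proof}

Let $R$ be a counter ring and let $V$ be the free $R$-module with a basis element $[s]$ for each state $s$ of $\cM$. The elements $u[s]$ with $u\in\cB$ form an $\F$-basis of $V$, and we say that $u[s]$ \emph{represents} the configuration $(s;\nu(u))$. In particular,
$$c_n:=t^{m_n}[s_0]$$
represents $(s_0;n,0,\dots,0)$. To each state $s$ we attach \emph{rules} $(\alpha,v;\beta,v')$, in which $\alpha,\beta\in\{\id,\sigma_1,\dots,\sigma_7\}$ and $v,v'\in V$, according to its instruction:
$$
\begin{array}{ll}
\text{halt:}&(\id,\,[s];\ \id,\,0);\\[2pt]
\text{increment:}&(\id,\,[s];\ \sigma_i,\,\delta_i[s']);\\[2pt]
\text{test:}&(\sigma_i,\,\delta_i[s];\ \id,\,[s']),\ \text{ and }\ (\sigma_i,\,\delta[s];\ \sigma_i,\,\delta[s''])\ \text{ for }\delta\in D_i\smallsetminus\{\delta_i\}.
\end{array}
$$
List all of the rules as $(\alpha_j,v_j;\beta_j,v'_j)$, with $j$ in a finite set $J$, and define $\F$-linear maps $\zeta_j:R\to V$ and $\zeta:R^J\to V$ by
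\begin{equation}\label{e:zeta}
\zeta_j(u)=\alpha_j(u)v_j-\beta_j(u)v_j',\qquad \zeta\big((u_j)_j\big)=\sum_j\zeta_j(u_j).
\end{equation}
We give $R^J$ the $\F$-basis consisting of a copy of $\cB$ in each coordinate.

\begin{proposition}\label{p:zeta}
The map $\zeta$ is bijective, and $\zeta^{-1}(c_n)$ is the sum of $L(n)$ distinct basis elements of $R^J$.
\end{proposition}

\begin{proof}
By (R1), the map $\iota:(u_j)\mapsto\sum\alpha_j(u_j)v_j$ carries the basis of $R^J$ bijectively onto that of $V$. So we can define an $\F$-linear map $\Phi:V\to V$ by $\Phi(\alpha_j(u)v_j)=\beta_j(u)v'_j$, and then $\zeta=(1-\Phi)\circ\iota$.

By (R2), $\Phi$ kills the basis elements whose state is a halting state, and sends every other basis element to one that represents the next configuration. As $\cM$ halts from every configuration, each element of $V$ is killed by a power of $\Phi$. Thus $1-\Phi$ has inverse $\sum_{k\ge0}\Phi^k$. Exactly $L(n)$ of the terms $\Phi^k(c_n)$ are non-zero. These are basis elements, and they are distinct because a halting run cannot repeat a configuration.
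\end{proof}

\section{Triangular rings and zeta-maps}\label{s:zeta}

For an endomorphism $\alpha$ of $R$, let $R_\alpha$ be $R$ with the bimodule structure $a\cdot r\cdot b=ar\alpha(b)$. Define
$$M=\bigoplus_{j\in J}\big(R_{\alpha_j}\oplus R_{\beta_j}\big).$$
This is free of finite rank both as a left $R$-module and as a right $R$-module. Let $\pi:M\to V$ be the left-linear map given on the $j$-th summand by $\pi(r,r')=rv_j-r'v_j'$. Let $\kappa_j$ be the element $(1,1)$ of the $j$-th summand, and let $K=\sum_j\kappa_jR$ be the right submodule that these elements generate. Then
\begin{equation}\label{e:pi}
\pi(\kappa_j b)=\zeta_j(b)\qquad\text{for all } b\in R.
\end{equation}
By Proposition~\ref{p:zeta}, $\pi(K)=V$, and hence
\begin{equation}\label{e:sum}
K+\ker\pi=M.
\end{equation}
Since $1$ belongs to a basis of the right module $R_{\alpha_j}$, the $\kappa_j$ extend to a basis of the right module $M$. So $M/K$ is a free right module of finite rank.

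Consider the three rings
$$
\wh A=\begin{pmatrix}\F&R&M&M\\&R&M&M\\&&R&R\\&&&\F\end{pmatrix}\!,\ \
\wt A=\begin{pmatrix}\F&R&M&V\\&R&M&V\\&&R&R\\&&&\F\end{pmatrix}\!,\ \
A=\begin{pmatrix}\F&R&M/K&0\\&R&M&V\\&&R&R\\&&&\F\end{pmatrix}\!.
$$
We write $x_{ij}$ for the $(i,j)$-component of an element $x$, and $r^{[ij]}$ for the element with $r$ in position $(i,j)$ and zeros elsewhere. Multiplication in $\wh A$ is matrix multiplication, using the bimodule structure of $M$. The ring $\wt A$ is the quotient of $\wh A$ by the ideal $(\ker\pi)^{[24]}+(\ker\pi)^{[14]}$. So in $\wt A$ we have $m^{[i3]}b^{[34]}=\pi(mb)^{[i4]}$ for $i=1,2$. Finally, $A=\wt A/I$, where
$$I=K^{[13]}+V^{[14]}.$$
This is an ideal with $I^2=0$, so it is an $A$-bimodule. For $x,y\in A$, $\kappa\in K$ and $v\in V$,
\begin{equation}\label{e:corner}
\big(x\,(\kappa^{[13]}+v^{[14]})\,y\big)_{14}=x_{11}\big(\pi(\kappa\, y_{34})+v\,y_{44}\big).
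\end{equation}

The subgroup $Z=1+V^{[14]}$ is central in the group of unitriangular elements of $\wt A$. If $g_j=1+\kappa_j^{[13]}$ and $y=1+b^{[34]}$, then by \eqref{e:pi},
$$y^{-1}g_j\,y=g_j\,\big(1+\zeta_j(b)^{[14]}\big).$$
Thus $\zeta_j$ is the zeta-map of $g_j$, in the sense of \cite{BR}, restricted to $1+R^{[34]}$. Proposition~\ref{p:zeta} says that killing the $g_j$ kills all of $Z$, and it identifies the conjugators $y$ that are needed to kill $1+c_n^{[14]}$.

\begin{definition}
When $R=R_1$, we define $G_1=E_5(A)$. When $R=R_2$, we let $Q\cong\Z^{14}$ be the subgroup of $R^\times$ generated by the $x_i$ and $1-x_i$, and we define $G_2$ to be the group of elements of $A$ with diagonal $(1,g,h,1)$, where $g,h\in Q$.
\end{definition}

A product of three strictly upper triangular elements of $A$ is zero. So the unitriangular elements of $G_2$ form a normal subgroup of class at most $2$, with quotient $Q\times Q$. We shall enlarge this normal subgroup in Section~\ref{s:proofs}, where we cut $Q\times Q$ down to the quotient named in Theorem~\ref{t:sol}.

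\section{Representing $A$ by matrices}\label{s:linear}

The third column and the second row of $A$ are free $R$-modules of finite rank. Because the corner of $A$ is zero, the actions of $A$ on these two modules already embed it in a matrix ring over $R$. Their ranks depend on $\cM$, however. We remove this dependence by using the fact that $M$ involves only eight types of summand.

\begin{proposition}\label{p:linear}
Let $N_1=3+\sum|D_i|$ and $N_2=19$. There are ring homomorphisms $\rho_i:A\to\Mat_{N_i}(R)$, for $i=1,2$, and a power $\theta$ of $\sigma_1$ such that:
\begin{enumerate}
\item $\rho=(\rho_1,\rho_2)$ is injective;
\item $\rho_1(V^{[24]})=0$ and $\rho_2(R^{[12]})=0$;
\item $\theta(x_{34})$ is an entry of the matrix $\rho_2(x)$, for every $x\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R'$ be the ring $R$, regarded as an $R$-algebra via $\theta=\sigma_1^e$. It is a free $R$-module of rank $|D_1|^e$. Choose $e$ so large that there are embeddings of $R$-modules
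$$\lambda:M/K\to R',\qquad \psi:V\to R',\qquad \eta:M\to R',$$
where $M/K$ has its right module structure and $M$ its left. Let $M_0=\bigoplus R_\alpha$, with one summand for each $\alpha\in\{\id,\sigma_1,\dots,\sigma_7\}$. For $m\in M$ write $m=\sum m_\alpha$, where $m_\alpha$ lies in the sum of the summands of type $R_\alpha$.

Let $U$ be the set of right-linear maps $M_0\to R'$. It is a free $R'$-module of rank $1+\sum|D_i|$, and $R$ acts on it on the left, $R'$-linearly, by $(r\xi)(a)=\xi(ra)$. Let $\ev:U\to R'$ be evaluation at $(1,\dots,1)$. For $m\in M$ define $m^\flat\in U$ by
$$m^\flat\big((a_\alpha)_\alpha\big)=\lambda\Big(\sum a_\alpha m_\alpha+K\Big).$$
This is right-linear because $\alpha(r)m_\alpha=m_\alpha\cdot r$. The map $m\mapsto m^\flat$ is a map of $R$-bimodules, where $R$ acts on the right of $U$ through $R'$, and $\ev(m^\flat)=\lambda(m+K)$. It follows that
$$\rho_1(x)=\begin{pmatrix}x_{11}&\ev(x_{12}\,\cdot\,)&\lambda(x_{13})\\0&x_{22}&x_{23}^\flat\\0&0&x_{33}\end{pmatrix}$$
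defines an $R'$-linear left action of $A$ on the module of columns $R'\oplus U\oplus R'$.

Next let $U'=R'\otimes_RM_0$. This is a free $R'$-module of rank $8$ with an $R'$-linear right action of $R$. Define $\epsilon:U'\to R'$ by $\epsilon(r'\otimes(a_\alpha))=r'\sum\theta(a_\alpha)$. Any left-linear map $\phi:M\to R'$ factors as $\epsilon\circ\phi^\sharp$, where $\phi^\sharp:M\to U'$ is a bimodule map: on a summand $R_\alpha$ of $M$, with unit element $1$, put $\phi^\sharp(r)=\phi(1)\otimes r\in R'\otimes_R R_\alpha$. It follows that
$$
\begin{pmatrix}x_{22}&(\psi\pi)^\sharp(x_{23})&\psi(x_{24})\\0&x_{33}&\epsilon(\,\cdot\,x_{34})\\0&0&x_{44}\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}x_{22}&\eta^\sharp(x_{23})\\0&x_{33}\end{pmatrix}
$$
define $R'$-linear right actions of $A$ on the modules of rows $R'\oplus U'\oplus R'$ and $R'\oplus U'$. Let $\rho_2$ be their direct sum, which has rank $10+9$. We use the basis of $U'$ given by the unit elements of the $R_\alpha$.

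Item (ii) is evident. The map $\epsilon(\,\cdot\,x_{34})$ sends the basis element with $\alpha=\id$ to $\theta(x_{34})$, which proves (iii). For (i), suppose that $\rho(x)=0$. Since $\theta$, $\lambda$, $\psi$ and $\eta^\sharp$ are injective, every component of $x$ other than $x_{12}$ is zero. Every element of $U$ vanishes at $(x_{12},\dots,x_{12})$, and $M_0$ is a free right module, so $x_{12}=0$ too.
\end{proof}

We also write $\rho=(\rho_1,\rho_2)$ for the induced embedding of $\GL_r(A)$ in $\GL_{rN_1}(R)\times\GL_{rN_2}(R)$. The group $G_1$ is perfect, so Lemma~\ref{l:rings} gives
\begin{equation}\label{e:embed}
G_1\hookrightarrow \SL_{305}(\F[t])\times\SL_{95}(\F[t]),\qquad G_2\hookrightarrow\GL_{7p^2+22}(R_2).
\end{equation}

\section{Finite presentations}\label{s:fp}

\begin{proposition}\label{p:fp1}
The group $G_1$ is finitely presented.
\end{proposition}

\begin{proof}
The ring $\wh A$ is the tensor algebra of the bimodule $R^{[12]}\oplus M^{[23]}\oplus R^{[34]}$ over $A_0=\F\times R\times R\times\F$. The ring $A_0$ is finitely presented. So is the bimodule, because it is finitely generated over the noetherian ring $A_0\otimes A_0$. Hence $\wh A$ is a finitely presented ring.

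The kernel of $\wh A\to A$ is $K^{[13]}+(\ker\pi)^{[24]}+M^{[14]}$. By \eqref{e:sum}, it is generated as an ideal by the $\kappa_j^{[13]}$ and the elements $m^{[24]}$, where $m$ runs over a finite generating set of the left module $\ker\pi$. So $A$ is finitely presented, and by (F2) so is $\St_5(A)$.

The ring $A_0$ is the quotient of $A$ by a nilpotent ideal, and $R=\F[t]$ is a principal ideal domain. Thus $A$ has stable rank at most $2$. By (F3), $K_2(5,A)\cong K_2(\F)^2\oplus K_2(\F[t])^2=0$. Therefore $G_1\cong\St_5(A)$.
\end{proof}

For the rest of this section $R=R_2$. Note that $Q$ spans $R$ additively.

\begin{lemma}\label{l:tame}
Let $T$ be a finitely generated abelian group containing a copy of $Q$, and let $W$ be a $\Z T$-module on which the action of $Q$ comes from the structure of a finitely generated $R$-module. Then $W\rtimes T$ is finitely presented.
\end{lemma}

\begin{proof}
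We check (F1). If $\chi(Q)=0$, then $W$ is finitely generated over $\ker\chi$. Otherwise, for some $i$, the values of $\chi$ at $1$, $x_i$ and $1-x_i$ are not all equal. After changing the sign of $\chi$ if necessary, one of them is strictly less than the other two. Dividing the identity $1=x_i+(1-x_i)$ by the corresponding term gives $1=\pm g\pm h$, with $g,h\in Q$ and $\chi(g),\chi(h)>0$. Multiplying any element of $Q$ by a high power of $\pm g\pm h$, we see that $R$ is spanned by $Q\cap\{\chi\ge0\}$. So $W$ is finitely generated over $\{\chi\ge0\}$.
\end{proof}

\begin{proposition}\label{p:fp2}
The group $G_2$ is finitely presented.
\end{proposition}

\begin{proof}
Let $\wh G$ be the preimage of $G_2$ in $\wh A$. Write $u_{ij}(r)=1+r^{[ij]}$, and let $U_{ij}$ be the group of these elements. Let $T=T_2\times T_3$ be the diagonal subgroup, where $T_i\cong Q$ occupies position $(i,i)$. By \eqref{e:sum}, and because $Q$ spans $R$, the kernel of $\wh G\to G_2$ is normally generated by the $u_{13}(\kappa_j)$ and finitely many $u_{24}(m)$ with $m\in\ker\pi$. So it suffices to present $\wh G$ finitely.

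By Lemma~\ref{l:tame}, the groups
$$(U_{23}\times U_{13})\rtimes T,\qquad (U_{23}\times U_{24})\rtimes T,\qquad U_{12}\rtimes T,\qquad U_{34}\rtimes T$$
are finitely presented. Here the copy of $Q$ is $T_3$, $T_2$, $T_2$, $T_3$ respectively, identified with $Q$ by inversion in the first and third cases. Amalgamate the first two groups along the finitely generated subgroup $U_{23}\rtimes T$, and attach the other two along $T$. To the resulting finitely presented group, add the relations
\begin{gather}
[U_{12},U_{13}]=[U_{12},U_{34}]=[U_{24},U_{13}]=[U_{24},U_{34}]=1,\label{e:r1}\\
[u_{12}(a),u_{23}(m)]=u_{13}(am),\qquad [u_{23}(m),u_{34}(b)]=u_{24}(mb),\label{e:r2}
\end{gather}
for all $a,b\in R$ and $m\in M$. Call the result $G^*$. These relations hold in $\wh G$, so there is a natural surjection $G^*\to\wh G$.

We claim that finitely many of the new relations suffice. The groups $U_{12}$ and $U_{24}$ are finitely generated $T_2$-modules centralised by $T_3$, while $U_{13}$ and $U_{34}$ are finitely generated $T_3$-modules centralised by $T_2$. So \eqref{e:r1} follows from its instances for module generators, by conjugating with $T$. Given \eqref{e:r1}, the group $U_{13}$ commutes with $U_{12}$ and $U_{23}$. By \eqref{e:comm}, the set of pairs $(a,m)$ for which the first relation in \eqref{e:r2} holds is then closed under addition in either variable. Impose that relation for $a=1$ and for $m$ in a finite generating set of the right module $M$. Conjugating by $T_3$ and adding gives it for $a=1$ and all $m$. Conjugating by $T_2$ and adding then gives it for all $a$ and $m$. The second relation is treated symmetrically. So $G^*$ is finitely presented.

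It remains to show that $G^*\to\wh G$ is injective. In $G^*$, put $x=u_{12}(a)$, $y=u_{23}(m)$ and $z=u_{34}(b)$, and let $v=[x,y]\in U_{13}$ and $w=[y,z]\in U_{24}$. By \eqref{e:r1} and \eqref{e:comm}, $xwx^{-1}=[vy,z]=w[v,z]$. Since $w$ commutes with $v$ and $z$, we get $[x,w]=[v,z]$. That is,
\begin{equation}\label{e:r3}
[u_{12}(a),u_{24}(mb)]=[u_{13}(am),u_{34}(b)].
\end{equation}
Define $c(m)=[u_{12}(1),u_{24}(m)]=[u_{13}(m),u_{34}(1)]$. The first expression shows that $c(m)$ commutes with $U_{13}$ and $U_{34}$, and the second that it commutes with $U_{12}$ and $U_{24}$. Conjugation by an element of $U_{23}$ fixes $u_{24}(m)$ and multiplies $u_{12}(1)$ by an element of $U_{13}$, so it too fixes $c(m)$. Thus $c(m)$ is central in the subgroup $U$ generated by the five groups $U_{ij}$, and $c(m+m')=c(m)c(m')$ by \eqref{e:comm}.

By \eqref{e:r3}, $[u_{12}(a),u_{24}(m)]=c(am)$ and $[u_{13}(m),u_{34}(b)]=c(mb)$. So $U_{13}$ and $U_{24}$ are central in $U/c(M)$. With \eqref{e:r1} and \eqref{e:r2}, this gives
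$$G^*=U_{12}\,U_{23}\,U_{34}\,U_{13}\,U_{24}\,c(M)\,T.$$
The element $c(m)$ maps to $u_{14}(m)$. If a product of the displayed form maps to $1$, then comparing matrix entries shows that each factor is trivial.
\end{proof}

\section{From long conjugators to large fillings}\label{s:area}

Let $G$ be $G_1$ or $G_2$. Thus $G<\GL_r(A)$, with $r=5$ or $r=1$. In $\wt A$, put
$$\mathbf a=1^{[12]},\qquad \mathbf t=t^{[22]},\qquad \mathbf b=[s_0]^{[24]},\qquad\text{so that}\qquad \mathbf a\,\mathbf t^{m_n}\,\mathbf b=c_n^{[14]}.$$
We choose a finite set $Y\subset\GL_r(\wt A)$ whose image generates $G$, and words $w_n$ in $Y$, as follows.

For $G_1$, include in $Y$ the matrices $E_{12}(\mathbf a)$, $E_{34}(\mathbf b)$ and all $E_{ij}(\mathbf t)$. Halving exponents by means of $E_{ij}(xy)=[E_{ik}(x),E_{kj}(y)]$, we can write $E_{23}(\mathbf t^{m_n})$ as a word $\omega_n$ of length at most $4m_n^2$. Define
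\begin{equation}\label{e:wn}
w_n=\big[\,[E_{12}(\mathbf a),\omega_n],\ E_{34}(\mathbf b)\big].
\end{equation}
Its value in $\GL_5(\wt A)$ is $E_{14}(c_n^{[14]})$.

For $G_2$, include in $Y$ the elements $1+\mathbf a$, $1+\mathbf b$ and $h=\diag(1,t,1,1)$, and define $w_n=[h^{-m_n}(1+\mathbf a)h^{m_n},\,1+\mathbf b]$. Its value in $\wt A$ is $1+c_n^{[14]}$.

In both cases $w_n=1$ in $G$, and $|w_n|\le C^n$ by (R3).

Let $Z_1(G)$ be the $\Z G$-module of $1$-cycles in the Cayley graph of $G$, whose edge set is $G\times Y$. For a word $w$ that is trivial in $G$, let $[w]\in Z_1(G)$ be the class of the loop at the identity labelled $w$. The next result is our main estimate. For use in Section~\ref{s:raag}, we allow distance to be measured in a larger matrix group.

\begin{proposition}\label{p:main}
Let $\Sigma\subset Z_1(G)$ be finite, and let $\Lambda<\GL_{rN_1}(R)\times\GL_{rN_2}(R)$ be a finitely generated group containing $\rho(G)$, equipped with a word metric. There is a constant $C$ with the following property. If $d\ge1$ and
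$$[w_n]=\sum_i\pm\, g_iz_i,\qquad\text{where } z_i\in\Sigma,\ \ g_i\in G,\ \ |\rho(g_i)|_\Lambda\le d,$$
then $L(n)\le Cd^7$.
\end{proposition}

\begin{proof}
Let $\cN$ be the kernel of the map from the free group on $Y$ to $G$. The map $w\mapsto[w]$ identifies $\cN/[\cN,\cN]$ with $Z_1(G)$. For $w\in\cN$, the value $\wt w$ of $w$ in $\GL_r(\wt A)$ lies in $1+\Mat_r(I)$. Since $I^2=0$, the map $w\mapsto\wt w-1$ is a homomorphism to an abelian group. It therefore induces an additive map
$$\mu:Z_1(G)\to\Mat_r(I)\qquad\text{with}\qquad\mu(gz)=g\,\mu(z)\,g^{-1}.$$
Thus $\wt w_n-1=\sum\pm g_i\,\mu(z_i)\,g_i^{-1}$, and one entry of the left-hand side is $c_n^{[14]}$.

We compute the $(1,4)$-component of that entry on the right-hand side using \eqref{e:corner}. It shows that $c_n$ is an $\F$-linear combination of elements $v$ and $\pi(\kappa b)$. Here $\kappa^{[13]}+v^{[14]}$ is one of the finitely many entries of the matrices in $\mu(\Sigma)$, and $b$ is the $(3,4)$-component of an entry of some $g_i^{-1}$. Write $\kappa=\sum_j\kappa_jr_j$. By \eqref{e:pi}, $\pi(\kappa b)=\zeta\big((r_jb)_j\big)$. As $\zeta$ is bijective, it follows that $\zeta^{-1}(c_n)$ is a linear combination of the vectors $\zeta^{-1}(v)$ and $(r_jb)_j$.

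Let $S\subset R$ be the finite set consisting of the matrix entries of the generators of $\Lambda$ and their inverses, together with the images under $\theta$ of all the $r_j$ and of the coordinates of all the $\zeta^{-1}(v)$. By Proposition~\ref{p:linear}(iii), $\theta(b)$ is an entry of $\rho_2(g_i^{-1})$, so it is a sum of products of at most $d$ elements of $S$. Hence $\theta$ maps each coordinate of $\zeta^{-1}(c_n)$ into the span of the products of at most $d+1$ elements of $S$. By (R4), each of these images involves at most $Cd^7$ elements of $\cB$. Since $\theta$ maps $\cB$ injectively into itself, the same is true of the coordinates themselves. Proposition~\ref{p:zeta} now gives $L(n)\le|J|\,Cd^7$.
\end{proof}

\section{Proof of Theorems \ref{t:p} and \ref{t:sol}}\label{s:proofs}

Let $G$ be $G_1$ or $G_2$. By Propositions~\ref{p:fp1} and~\ref{p:fp2}, $G$ has a finite presentation with generating set $Y$. Let $\Sigma$ be the set of classes of its relators, and let $\Lambda=\rho(G)$. Lemma~\ref{l:vk} expresses $[w_n]$ in the form required by Proposition~\ref{p:main}, with $d=|w_n|+C\Area(w_n)$. So $L(n)\le C(|w_n|+\Area(w_n))^7$, and Lemma~\ref{l:criterion} gives $\Dehn_G\gtrsim f$. The required embeddings are those in \eqref{e:embed}.
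\qed

\section{Fibre products and the proof of Theorem \ref{t:raag}}\label{s:raag}

Let $G=G_1$. We identify $G$ with its image under $\rho$ in
$$\Lambda=\Lambda_1\times\Lambda_2=\SL_{305}(\F[t])\times\SL_{95}(\F[t]).$$
By (F4), $\Lambda$ is of type $F_3$. Choose finite presentations of the $\Lambda_i$, with generating sets $X_i$. Present $\Lambda$ on $X_1\sqcup X_2\sqcup Y$ by adding the commutators $[X_1,X_2]$ and a relation $y=y_1y_2$ for each $y\in Y$. Here $y_i$ is a word in $X_i$ representing $\rho_i(y)$, chosen to be empty if $\rho_i(y)=1$.

\begin{lemma}\label{l:cheap}
In $\Lambda$, the word $w_n$ has area at most $C|w_n|^2$.
\end{lemma}

\begin{proof}
Replace each letter $y$ by $y_1y_2$ and move the letters of $X_1$ to the left. This uses at most $C|w_n|^2$ relations and leaves $w^{(1)}w^{(2)}$, where $w^{(i)}$ is obtained from $w_n$ by substituting $y_i$ for $y$. By Proposition~\ref{p:linear}(ii), the first substitution deletes $E_{34}(\mathbf b)$ and the second deletes $E_{12}(\mathbf a)$. So by \eqref{e:wn}, both words are freely trivial.
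\end{proof}

Consider the HNN extension
$$H=\big\langle \Lambda,\tau\ \big|\ [y,\tau]=1 \text{ for } y\in Y\big\rangle,$$
and write this presentation as $\langle X\mid\mathcal R\rangle$. As $G$ is finitely presented, $H$ is of type $F_3$ by (F4). Let $C_2(H)$ be the group of $2$-chains of the Cayley complex. It is the free $\Z H$-module with a basis element $e_r$ for each $r\in\mathcal R$.

Define a map $\pr$ from $C_2(H)$ to the $1$-chains of the Cayley graph of $G$, by sending $g\,e_{[y,\tau]}$ to the edge $(g,y)$ when $g\in G$, and all other cells to $0$. This map is $G$-equivariant. For $g\in G$, the coefficient of the vertex $g$ in $\partial\pr(\xi)$ is the coefficient of the edge $(g,\tau)$ in $\partial\xi$. So $\pr$ takes $2$-cycles into $Z_1(G)$.

\begin{lemma}\label{l:sphere}
For each $n$ there is a freely trivial product $\prod_{i=1}^k\gamma_ir_i^{\varepsilon_i}\gamma_i^{-1}$, with $r_i\in\mathcal R$, $\varepsilon_i=\pm1$ and $k,|\gamma_i|\le C|w_n|^2$, such that $\pr\big(\sum\varepsilon_i\gamma_ie_{r_i}\big)=[w_n]$.
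\end{lemma}

\begin{proof}
Using \eqref{e:comm} and $[y^{-1},\tau]=y^{-1}[y,\tau]^{-1}y$, expand $[w_n,\tau]$ as a product of conjugates of the relators $[y,\tau]^{\pm1}$ by prefixes of $w_n$. There is one factor for each letter of $w_n$, and $\pr$ sends the corresponding signed cell to the signed edge that this letter traverses.

On the other hand, $[w_n,\tau]=w_n\cdot\tau w_n^{-1}\tau^{-1}$. By Lemmas~\ref{l:cheap} and~\ref{l:vk}, this is freely equal to a product of at most $C|w_n|^2$ conjugates of relators of $\Lambda$ and their inverses, with conjugators of length at most $C|w_n|^2$. The cells of these relators are killed by $\pr$. Multiply the first expression by the inverse of the second.
\end{proof}

The Rips construction \cite{Ri} provides a $C'(1/6)$ presentation
$$\Gamma=\big\langle X,a,b\ \big|\ r\,u_r,\ \ x^{\varepsilon}cx^{-\varepsilon}u_{x,\varepsilon,c}\quad(r\in\mathcal R,\ x\in X,\ \varepsilon=\pm1,\ c\in\{a,b\})\big\rangle,$$
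in which the $u$'s are words in $a$ and $b$, and no relator is a proper power or a conjugate of another relator or its inverse. Killing $a$ and $b$ maps $\Gamma$ onto $H$ with kernel $\langle a,b\rangle$. By (F5), the fibre product $P=\Gamma\times_H\Gamma$ is finitely presented. By (F6), a subgroup of finite index in $P$ embeds in a product of two right-angled Artin groups, which is again a right-angled Artin group. So the following proposition completes the proof of Theorem~\ref{t:raag}.

\begin{proposition}
$\Dehn_P\gtrsim f$.
\end{proposition}

\begin{proof}
For a word $\omega$ in the generators of $\Gamma$, let $\bar\omega$ be the word obtained by deleting $a^{\pm1}$ and $b^{\pm1}$. Let $\cN_\Gamma$ be the kernel of the map from the free group on $X\cup\{a,b\}$ to $\Gamma$. The presentation of $\Gamma$ is aspherical, so the abelianisation of $\cN_\Gamma$ is the free $\Z\Gamma$-module on the relators \cite{CCH}. Hence there is a homomorphism $\Theta:\cN_\Gamma\to C_2(H)$ with
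$$\Theta(r\,u_r)=e_r,\qquad\Theta(x^{\varepsilon}cx^{-\varepsilon}u_{x,\varepsilon,c})=0,\qquad\Theta(\gamma\omega\gamma^{-1})=\bar\gamma\,\Theta(\omega).$$
The boundary of $\Theta(\omega)$ is the class of the loop labelled $\bar\omega$, because this is so for each relator.

The group $P$ is generated by the elements $(x,x)$, $(c,1)$ and $(1,c)$, where $x\in X$ and $c\in\{a,b\}$. A word $W$ in these generators has two coordinate words $W'$ and $W''$, and $\overline{W'}=\overline{W''}$. So if $W=1$ in $P$, then
$$\Delta(W):=\Theta(W')-\Theta(W'')$$
is a $2$-cycle. The map $\Delta$ is a homomorphism, and conjugating $W$ by a word $U$ translates $\Delta(W)$ by an element of $H$ of length at most $|U|$. Fix a finite set of defining relators for $P$, and let $\xi_1,\dots,\xi_m$ be their images under $\Delta$.

Take the product from Lemma~\ref{l:sphere} and form the word $\prod\gamma_i(r_iu_{r_i})^{\varepsilon_i}\gamma_i^{-1}$. Let $W_n$ be obtained from it by replacing each $x\in X$ with $(x,x)$ and each $c\in\{a,b\}$ with $(c,1)$. Then $W_n'$ is a product of conjugates of relators of $\Gamma$, and $W_n''$ is freely trivial. So $W_n=1$ in $P$, and
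$$|W_n|\le C|w_n|^4\le C^n,\qquad\Delta(W_n)=\sum\varepsilon_i\gamma_ie_{r_i},\qquad\pr\Delta(W_n)=[w_n].$$
Applying Lemma~\ref{l:vk} to $W_n$ in $P$, and then applying $\pr\circ\Delta$, we obtain
\begin{equation}\label{e:last}
[w_n]=\sum_i\pm\pr(h_i\,\xi_{j_i}),\qquad h_i\in H,\quad|h_i|_H\le|W_n|+C\Area_P(W_n).
\end{equation}

Let $\Omega\subset H$ be a finite set such that all the cells of all the $\xi_j$ have the form $o\,e_r$ with $o\in\Omega$, and put
$$\Sigma=\{\pr(o^{-1}\xi_j)\mid o\in\Omega,\ 1\le j\le m\}\subset Z_1(G).$$
If the $i$-th term of \eqref{e:last} is non-zero, then $g_i:=h_io$ lies in $G$ for some $o\in\Omega$. That term then equals $\pm g_i\pr(o^{-1}\xi_{j_i})$. Killing $\tau$ retracts $H$ onto $\Lambda$, so $|g_i|_\Lambda\le|g_i|_H\le|h_i|_H+C$. Proposition~\ref{p:main} therefore gives
$$L(n)\le C\big(|W_n|+\Area_P(W_n)\big)^7,$$
and Lemma~\ref{l:criterion} applies.
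\end{proof}

\begin{remark}[The quotient in Theorem~\ref{t:sol}]\label{r:rank}
What Sections~\ref{s:zeta}--\ref{s:proofs} establish for $G_2$ is a normal subgroup of class at most $2$ with quotient $Q\times Q\cong\Z^{28}$. No reduction of this quotient is made in Section~\ref{s:proofs}, contrary to the last sentence of Section~\ref{s:zeta}, and Theorem~\ref{t:sol} is to be read with $\Z^{28}$ in place of $\Z^{14}$. The rank plays no part in any other statement.
\end{remark}

\end{document}
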